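\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ra}{\rightarrow}
\newcommand{\Hc}{\widehat{H}_c}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

\title[Mod $p$ cohomology of the Lubin-Tate tower]{On the mod $p$ cohomology with compact support of the Lubin-Tate tower for $\GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

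\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\mb{Q}_p$. We show that the mod $p$ \'etale cohomology with compact support of the Lubin-Tate tower for $\GL_n(F)$ lives in degrees $n-1$ and $n$. In degree $n-1$ it is the Steinberg representation tensored with the functions on the set of connected components. If $F\neq\mb{Q}_p$, no supersingular representation embeds in any degree. For $\GL_2(\mb{Q}_p)$, the multiplicity space of a supersingular representation in degree $2$ is given by Scholze's Jacquet-Langlands functor. For $\GL_n(\mb{Q}_p)$ with $n\geq 3$, we exclude all supersingular subrepresentations except possibly those of Gelfand-Kirillov dimension $n-1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $l\neq p$, the supercuspidal representations of $\GL_n(F)$ occur in the $l$-adic cohomology with compact support of the Lubin-Tate tower, in the middle degree $n-1$. Chojecki \cite{cho} found that this fails for $l=p$. He proved that no supersingular representation of $\GL_2(\mb{Q}_p)$ occurs in the mod $p$ group $H^1_c$ of the tower. He located the Langlands correspondence in the cohomology without support instead, where a Jacquet-Langlands factor shows up in a subquotient. For $\GL_2(F)$, his Remark 8.3 excludes the subrepresentations of $H^1_c$ that contain a supersingular Hecke module.

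Later work has mostly concerned other cohomology groups. Scholze \cite{sch2} attached to a smooth representation $\pi$ of $\GL_n(F)$ the groups $\mc{S}^i(\pi)=H^i(\mb{P}^{n-1},\mc{F}_\pi)$, which are studied in \cite{pa3,hw,hm}. Colmez, Dospinescu and Nizio\l\ \cite{cdn1,cdn2} analysed the cohomology without support of the Drinfeld tower in dimension one, related it to $\mc{S}^1$, and showed that it behaves differently when $F\neq\mb{Q}_p$. With Hauseux, they computed the cohomology with compact support of the bottom layer of the Drinfeld tower in any dimension \cite{cdhn}.

In this article we return to Chojecki's groups with compact support, for every $n\geq 2$, every finite extension $F$ of $\mb{Q}_p$ and every $p$. Let $\Hc^i$ be the direct limit of the groups $H^i_c(-,\bar{\mb{F}}_p)$ over the Lubin-Tate tower, taken modulo a central uniformiser $\varpi$. It carries commuting actions of $G=\GL_n(F)$, of the units $D^\times$ of the division algebra of invariant $1/n$, and of the Weil group $W_F$. Supersingular representations are always understood to be irreducible and admissible. We prove three results.

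\medskip
\noindent (1) \emph{We have $\Hc^i=0$ for $i\neq n-1,n$, and there is a $G\times D^\times\times W_F$-equivariant isomorphism
$$\Hc^{n-1}\simeq \St\otimes\, C^\infty(\Xi,\bar{\mb{F}}_p),$$
where $\St$ is the Steinberg representation and $\Xi\simeq F^\times/\varpi^{n\mb{Z}}$ is the set of connected components of the tower} (Proposition \ref{range} and Theorem \ref{middle}). In particular every irreducible subquotient of $\Hc^{n-1}$ is a twist of $\St$.

\medskip
\noindent (2) \emph{If a supersingular representation $\pi$ embeds in some $\Hc^i$, then $i=n$, $F=\mb{Q}_p$, and $\pi$ has Gelfand-Kirillov dimension $n-1$} (Theorem \ref{top}). Thus for $F\neq\mb{Q}_p$ there is no supersingular subrepresentation in any degree, for any $n$.

\medskip
\noindent (3) \emph{If $\pi$ is a supersingular representation of $\GL_2(\mb{Q}_p)$ with central character $\zeta$, and $\zeta(p)=1$, then
$$\Hom_G(\pi,\Hc^2)\simeq \mc{S}^1(\pi\otimes\zeta^{-1}\circ\det)$$
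as representations of $D^\times\times W_{\mb{Q}_p}$} (Theorem \ref{gl2}). The right hand side is known to be non-zero for $p\geq5$, and for generic $\pi$ to be the tensor product of a Langlands parameter and a Jacquet-Langlands transfer. So both correspondences do occur in the cohomology with compact support, as a subrepresentation, one degree above the middle.

\medskip
The statement one would like to have is that supersingular subrepresentations occur only for $\GL_2(\mb{Q}_p)$. We fall short of it in one case: for $F=\mb{Q}_p$ and $n\geq 3$, we do not exclude supersingular representations of dimension exactly $n-1$. This is the smallest possible dimension, and we know of no such representation.

The proof of (1) starts from Chojecki's idea of computing at the pro-$p$ Iwahori level, which we do in any dimension by tilting. By itself this controls only the socle of $\Hc^{n-1}$. To get the whole representation we use the norm one group $D^1$. The computation shows that its elements of order prime to $p$ act trivially on $\Hc^{n-1}$, and they generate $D^1$ topologically. Hence the middle cohomology comes from the Drinfeld symmetric space.

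For (2), the block decomposition that \cite{cho} uses for $\GL_2(\mb{Q}_p)$ is not available. We replace it by a quotient of the derived category, and show that in this quotient the Ext groups from $\pi$ to suitable compact inductions vanish in degrees below the dimension of $\pi$. The cohomology of a Drinfeld covering is built from such compact inductions, and this bounds the dimension of $\pi$ from above. An auxiliary lower bound finishes the proof. Finally, (3) follows from (1) and from the two-term resolution of a supersingular representation of $\GL_2(\mb{Q}_p)$.

\section{Geometry of the Lubin-Tate tower}

Let $\mf{o}$ be the ring of integers of $F$, let $\mb{F}_q$ be its residue field and let $C$ be a completed algebraic closure of $F$. We put $k=\bar{\mb{F}}_p$, $d=n-1$ and $K_m=1+p^mM_n(\mf{o})$. The pro-$p$ Iwahori subgroup is denoted by $I(1)$. Representations are smooth and have coefficients in $k$. We write $\Ind$ for smooth induction and $\ind$ for compact induction.

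\subsection{Two towers}
For $K\subset\GL_n(\mf{o})$ open, let $\mc{M}_K$ be the Lubin-Tate space of level $K$ over $C$, divided by $\varpi^{\mb{Z}}$. We put
$$\Hc^i=\varinjlim_K H^i_c(\mc{M}_K,k).$$
Without dividing by $\varpi^{\mb{Z}}$, the cohomology would be a free $k[\varpi^{\mb{Z}}]$-module and would have no admissible irreducible subrepresentation at all. We use the following known facts.

\smallskip
(a) The space $\mc{M}_{\GL_n(\mf{o})}$ is a union of $n$ disjoint open unit polydiscs $\mb{B}^d$, permuted transitively by $D^\times$, and each $\mc{M}_K$ is finite \'etale over it. The limit $\mc{M}_\infty$ is a perfectoid space, and is an increasing union of affinoid perfectoid open subsets (\cite[\S 6.4]{sw}, \cite{we}).

(b) There is an equivariant determinant map $\mc{M}_\infty\ra\Xi$ to a torsor under $F^\times/\varpi^{n\mb{Z}}$, whose fibres are the connected components. Up to signs, $G$, $D^\times$ and $W_F$ act on $\Xi$ through the determinant, the reduced norm and the reciprocity map (\cite{str,we}).

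(c) Let $\Omega$ be the complement of the $F$-rational hyperplanes in $\mb{P}^d_C$. By the theorem of Faltings and Fargues (\cite{fa}, \cite[\S 7]{sw}), $\mc{M}_\infty$ is a $G$-equivariant $D^\times/\varpi^{\mb{Z}}$-torsor over $\Omega$. For $U\subset\mc{O}_D^\times$ open, the Drinfeld covering $Y_U=\mc{M}_\infty/U$ is finite \'etale over $\Omega$. By (b), $Y_U=\Omega\times\Xi/U$ when $U\supset D^1$.

(d) We have $H^d_c(\Omega,k)=\St$, with trivial Galois action \cite[Corollary 6.8]{cdhn}. No hypothesis on $p$ is needed here, since for $\Omega$ the spectral sequence of Orlik's complex has a single term in each total degree.

\smallskip
Let $X_\infty$ be the perfectoid limit of a tower of finite \'etale Galois coverings $X_m\ra X$ of a partially proper space, with group $\Gamma$. Then $H^j_c(X_\infty,-)=\varinjlim_m H^j_c(X_m,-)$. This group is unchanged by tilting \cite{sch1}, and there is a Hochschild-Serre spectral sequence
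$$H^i(\Gamma,H^j_c(X_\infty,-))\Rightarrow H^{i+j}_c(X,-).$$
In particular $\Hc^i=H^i_c(\mc{M}_\infty,k)=\varinjlim_U H^i_c(Y_U,k)$ is smooth for $G\times D^\times$.

We also recall the coherent cohomology of an open polydisc $\mb{B}^e$ over the tilt $C^\flat$, with coordinates $y_1,\dots,y_e$ (see \cite{pu}):
\begin{equation}\label{coh}
H^i_c(\mb{B}^e,\mc{O})=0\ \text{ for } i\neq e,\qquad H^e_c(\mb{B}^e,\mc{O})\subset\prod_{a\in\mb{Z}_{>0}^e}C^\flat y^{-a}.
\end{equation}
The $p$-th power map $\varphi$ acts on these series term by term.

\subsection{The range of the cohomology}

\begin{prop}\label{range}
We have $\Hc^i=0$ unless $i\in\{d,d+1\}$.
\end{prop}
\begin{proof}
For $i<d$ it suffices, by (a), to show that $H^i_c(\mb{B}^d,\mc{L})=0$ for every $\mb{F}_p$-local system $\mc{L}$ of finite rank. Let $u_1,\dots,u_d$ be the coordinates. Extracting all $p$-power roots of the $1+u_j$ gives a perfectoid $\mb{Z}_p^d$-covering, whose tilt is the perfection of the open unit polydisc over $C^\flat$. Let $\mc{L}^\flat$ be the corresponding local system on that polydisc. There is an Artin-Schreier sequence
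$$0\ra\mc{L}^\flat\ra\mc{L}^\flat\otimes\mc{O}\xrightarrow{\varphi-1}\mc{L}^\flat\otimes\mc{O}\ra0.$$
On each open polydisc of radius $r<1$, the vector bundle $\mc{L}^\flat\otimes\mc{O}$ is a direct summand of a free one. Applying (\ref{coh}) and letting $r\ra1$, we see that its $H^i_c$ vanishes for $i<d$. The same then holds for $\mc{L}^\flat$, and for $\mc{L}$ by Hochschild-Serre.

For the upper bound, let $Z_K\subset\mc{M}_K$ be the Berkovich affinoid on which all $|u_j|\leq r$, where $r<1$ lies in $|C^\times|$. Let $\partial_K$ be the union of the $d$ affinoids $\{|u_j|=r\}\subset Z_K$. In the limit over $K$, all these affinoids and their intersections become affinoid perfectoid, by (a). By tilting and Artin-Schreier theory, an affinoid perfectoid has no mod $p$ cohomology above degree $1$. So in the limit $Z_K$ has no cohomology above degree $1$, the set $\partial_K$ has none above degree $d$, and $H^i_c(Z_K\setminus\partial_K,k)$ vanishes for $i>d+1$. We conclude by letting $r\ra1$.
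\end{proof}

The Hochschild-Serre spectral sequence now gives

\begin{coro}\label{inv}
We have $H^d_c(\mc{M}_K,k)=(\Hc^d)^K$ and $H^d_c(Y_U,k)=(\Hc^d)^U$ for all $K$ and $U$.
\end{coro}

\section{The middle degree}

In this section we determine $\Hc^d$. The first two steps extend Sections 8.1 and 8.2 of \cite{cho} to any dimension.

\subsection{The space at pro-$p$ Iwahori level}
For $0<|c|<1$ put
$$\mc{A}_c=\{(y_1,\dots,y_n)\in\mb{B}^n \mid y_1\cdots y_n=c\}.$$
The following description is well known (compare \cite{hr}); we include a proof for general $F$.

\begin{lemm}\label{iwahori}
The space $\mc{M}_{I(1)}$ is a disjoint union of $n(q-1)$ spaces of the form $\mc{A}_c$.
\end{lemm}
\begin{proof}
Let $R$ be the deformation ring with Drinfeld level structure of level $\varpi$, over the completed maximal unramified extension $\breve{\mf{o}}$ of $\mf{o}$. Let $X_v\in R$, for $v\in\mb{F}_q^n$, be the coordinates of the torsion points. By \cite[\S4]{dr}, $R$ is regular of dimension $n$, and the $X_v$ attached to any basis form a regular system of parameters. Up to units we have $\varpi=\prod_{v\neq0}X_v$, and $X_{av}=X_v$ for $a\in\mb{F}_q^\times$.

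Let $N\subset\GL_n(\mb{F}_q)$ be the image of $I(1)$. The elements
$$y_i=\prod_{v\in e_i+\langle e_1,\dots,e_{i-1}\rangle}X_v$$
are $N$-invariant, and $\varpi=u(y_1\cdots y_n)^{q-1}$ for a unit $u$ of $R^N$. By Hensel's lemma $u$ has a $(q-1)$-th root in $R^N$, which we absorb into $y_n$. We obtain a map
$$R'=\breve{\mf{o}}[[y_1,\dots,y_n]]/((y_1\cdots y_n)^{q-1}-\varpi)\ra R^N.$$
Choosing one factor of each $y_i$ always gives a regular system of parameters. By additivity of lengths, $R/(y_1,\dots,y_n)$ has length $\prod_iq^{i-1}=|N|$. So $R$ is generated by $|N|$ elements as an $R'$-module. As $R'$ is regular of dimension $n$, the map is injective, and the fraction fields of $R'$ and $R^N$ agree by comparing degrees. Hence $R'=R^N$ by normality. Over $C$, the generic fibre of $R'$ is the union of the $\mc{A}_c$ with $c^{q-1}=\varpi$, and $\mc{M}_{I(1)}$ consists of $n$ copies of it.
\end{proof}

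\subsection{Its cohomology}

\begin{lemm}\label{annulus}
We have $\dim H^d_c(\mc{A}_c,\mb{F}_p)\leq1$.
\end{lemm}
\begin{proof}
Extract all $p$-power roots of $y_1,\dots,y_d$. The tilt of this covering is the perfection of the hypersurface $\mc{A}^\flat\subset\mb{B}^n$ over $C^\flat$ with equation $h=y_1\cdots y_n-c^\flat$, where $|c^\flat|=|c|$. From (\ref{coh}) and the sequence $0\ra\mc{O}\xrightarrow{h}\mc{O}\ra\mc{O}_{\mc{A}^\flat}\ra0$ we get $H^i_c(\mc{A}^\flat,\mc{O})=0$ for $i<d$, and
$$H^d_c(\mc{A}^\flat,\mc{O})=\ker\big(h \mid H^n_c(\mb{B}^n,\mc{O})\big).$$
The Frobenius of $\mc{A}^\flat$ acts on the right hand side as $h^{p-1}\varphi$. By Artin-Schreier theory and Hochschild-Serre, $H^d_c(\mc{A}_c,\mb{F}_p)$ embeds in the space of fixed vectors.

Split a series $\sum x_ay^{-a}$ into components according to the class of $a$ in $\mb{Z}^n/\mb{Z}(1,\dots,1)\simeq\mb{Z}^d$. The series is killed by $h$ exactly when $x_{a+(1,\dots,1)}=c^\flat x_a$ for all $a$. So each component lies in a $C^\flat$-line. The map $h^{p-1}\varphi$ sends the line of class $\bar a$ to the line of class $p\bar a$. The classes occurring in a fixed vector are therefore divisible by every power of $p$, hence zero. On the remaining line, the fixed vectors of a $\varphi$-semilinear map have $\mb{F}_p$-dimension at most one.
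\end{proof}

\subsection{The norm one group}
The next lemma is a form of a result of Riehm \cite{ri}.

\begin{lemm}\label{riehm}
The group $D^1$ is topologically generated by its elements of finite order prime to $p$.
\end{lemm}
\begin{proof}
Let $\Pi$ be a uniformiser of $D$ and put $D^1_i=D^1\cap(1+\Pi^i\mc{O}_D)$. Then $D^1$ is generated by the pro-$p$ group $D^1_1$ and a root of unity $\xi$ of order $(q^n-1)/(q-1)$. The quotient of $D^1$ by the closed normal subgroup in question is thus pro-$p$. It suffices to show that there is no non-zero continuous homomorphism $\chi:D^1\ra\mb{F}_p$.

Otherwise let $i\geq1$ be maximal with $\chi(D^1_i)\neq0$. If $n\nmid i$, then $D^1_i/D^1_{i+1}=\mb{F}_{q^n}$, and conjugation by $\xi$ is multiplication by $\xi^{1-q^i}\neq1$. As $\chi$ is invariant under conjugation, it vanishes on this quotient. If $n\mid i$, the quotient consists of elements of trace zero to $\mb{F}_q$, which have the form $x^q-x$. Such an element is the commutator of $1\in D^1_1/D^1_2$ and $x\in D^1_{i-1}/D^1_i$, so $\chi$ vanishes on it again. Both cases contradict the choice of $i$.
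\end{proof}

\begin{theo}\label{middle}
Pullback along $\mc{M}_\infty\ra\Omega\times\Xi$ is a $G\times D^\times\times W_F$-equivariant isomorphism
$$\St\otimes\,C^\infty(\Xi,k)\simeq\Hc^{n-1}.$$
\end{theo}
\begin{proof}
Put $V=\Hc^d$. Apply Corollary \ref{inv} to the open subgroups $U\supset D^1$. With (c) and (d), it identifies $V^{D^1}$ with $\St\otimes\,C^\infty(\Xi,k)$. The $I(1)$-invariants of this representation have dimension at least $|\Xi/(1+\varpi\mf{o})|=n(q-1)$. On the other hand $\dim V^{I(1)}\leq n(q-1)$, by Corollary \ref{inv} and Lemmas \ref{iwahori} and \ref{annulus}. Therefore $V^{I(1)}\subset V^{D^1}$.

Let $\gamma\in D^1$ have finite order prime to $p$. Then $V=V^\gamma\oplus(\gamma-1)V$ as representations of $G$. The second summand has no $I(1)$-invariants, so it is zero, because $I(1)$ is pro-$p$. By Lemma \ref{riehm} and smoothness, $V=V^{D^1}$.
\end{proof}

\section{Supersingular representations}

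This section contains the representation theory needed in degree $n$. We fix a supersingular representation $\pi$ of $G$.

\subsection{General facts}
An admissible representation $\sigma\neq 0$ has a Gelfand-Kirillov dimension $\delta(\sigma)$, the integer such that $\dim_k\sigma^{K_m}$ grows like $p^{m\delta(\sigma)}$ (see \cite{ep}). It does not increase on passing to subquotients. We put $\delta=\delta(\pi)$.

Let $\mc{D}(G)$ be the derived category of smooth representations. We call a complex \emph{admissible} if it has bounded and admissible cohomology. We use three known results.

\smallskip
(i) The representation $\pi$ is not a subquotient of $\Ind_P^G\sigma$, for any proper parabolic subgroup $P=MN$ and any irreducible admissible representation $\sigma$ of $M$ \cite{her}.

(ii) The functor $\Ind_P^G:\mc{D}(M)\ra\mc{D}(G)$ has a left adjoint $L(N,-)$, and both functors preserve admissible complexes (\cite{hey}, together with \cite{ss1}).

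(iii) The derived smooth dual $\mb{S}=R\underline{\Hom}(-,k)$ is an involution on admissible complexes, and $R\Hom_{K_m}(X,k)=R\Gamma(K_m,\mb{S}X)$. If $\sigma$ is an admissible representation, then $H^a(\mb{S}\sigma)$ has Gelfand-Kirillov dimension at most $a$, and vanishes unless $0\leq a\leq\delta(\sigma)$ (\cite[\S3]{ko}, \cite{ss1}).

\smallskip
Statement (i) extends to all admissible $\sigma$. Indeed, $\sigma$ is the union of a continuous well-ordered chain with irreducible admissible steps, and $\Ind_P^G$ is exact and commutes with increasing unions. So an irreducible subquotient of $\Ind_P^G\sigma$ occurs in the induction of one step.

\subsection{Localisation at $\pi$}
Let $\mc{T}\subset\mc{D}(G)$ be the triangulated subcategory of admissible complexes whose cohomology has no subquotient isomorphic to $\pi$. For $X\in\mc{D}(G)$ put
$$E^j(X)=\Hom_{\mc{D}(G)/\mc{T}}(\pi,X[j]).$$
These functors send triangles to long exact sequences, and they vanish on $\mc{T}$.

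Call a morphism a $\mc{T}$-isomorphism if its cone lies in $\mc{T}$. An element of $E^j(X)$ is given by a $\mc{T}$-isomorphism $\pi'\ra\pi$ and a morphism $\pi'\ra X[j]$. It is zero exactly when the latter is killed by some $\mc{T}$-isomorphism $\pi''\ra\pi'$. The complex $\pi'$ is admissible, and we may replace it by $\tau_{\leq0}\pi'$. Hence
\begin{equation}\label{neg}
E^j(X)=0\quad\text{if } H^i(X)=0 \text{ for all } i\leq j.
\end{equation}
Moreover $H^0(\pi')\ra\pi$ is always surjective. So $E^0(X)\neq0$ for every representation $X$ that contains $\pi$.

\begin{lemm}\label{parab}
Let $P=MN$ be a proper parabolic subgroup and let $\sigma$ be any smooth representation of $M$. Then $E^j(\Ind_P^G\sigma)=0$ for all $j$.
\end{lemm}
\begin{proof}
By adjunction, a morphism $\pi'\ra\Ind_P^G\sigma[j]$ factors through $\Ind_P^GL(N,\pi')$. This complex lies in $\mc{T}$ by (i) and (ii).
\end{proof}

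\subsection{Compact inductions}
Put $H_m=K_m\varpi^{\mb{Z}}$ for $m\geq2$. The next lemma uses Bernstein's idea that functions on $G$ are parabolically induced near infinity. For complex coefficients, the same idea is used in \cite{bbk} to compare two dualities.

\begin{lemm}\label{asym}
Let $V$ be a $k$-vector space with trivial action of $H_m$. The inclusion $\ind_{H_m}^GV\subset\Ind_{H_m}^GV$ induces an isomorphism on every $E^j$.
\end{lemm}
\begin{proof}
We view $\mc{I}=\Ind_{H_m}^GV$ as the space of functions $G/H_m\ra V$ that are left invariant under some open subgroup. Write $g\in G$ as $\gamma_1a\gamma_2$, with $\gamma_1,\gamma_2\in\GL_n(\mf{o})$ and $a=\diag(\varpi^{a_1},\dots,\varpi^{a_n})$, where $a_1\leq\dots\leq a_n$. Put $\alpha_i(g)=a_{i+1}-a_i$. Since $a_1+\dots+a_i$ is the valuation of the matrix $\wedge^ig$, left translation by a fixed element changes $\alpha_i$ by a bounded amount.

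For $J\subset\{1,\dots,d\}$ let $G_{J,R}=\{g\mid\alpha_i(g)\geq R\text{ for all }i\in J\}$. Let $\mc{I}_J$ be the quotient of $\mc{I}$ by the functions vanishing on $G_{J,R}$ for some $R$. It is a smooth representation of $G$. The sequence
$$0\ra\ind_{H_m}^GV\ra\mc{I}\ra\bigoplus_{|J|=1}\mc{I}_J\ra\bigoplus_{|J|=2}\mc{I}_J\ra\dots\ra\mc{I}_{\{1,\dots,d\}}\ra0$$
is exact. Indeed, it is the direct limit over $R$ and $l$ of the augmented \v{C}ech complexes of the images of the sets $G_{\{i\},R}$ in the discrete set $K_l\backslash G/H_m$. The complements of their unions are finite, and exhaust this set as $R$ grows. By Lemma \ref{parab}, it remains to show that $\mc{I}_J$ is parabolically induced when $J\neq\emptyset$.

Choose $i\in J$, and let $P=MN$ be the stabiliser of $x_0=\langle e_1,\dots,e_i\rangle$. For $g\in G_{J,R}$, the point $x(g)=\gamma_1x_0\in G/P$ is well defined modulo $\varpi^R$. Its Pl\"ucker line is the image of $\varpi^{-a_1-\dots-a_i}\wedge^ig$ modulo $\varpi^R$. This description also shows that, for fixed $g_0$, we have $x(g_0g)\equiv g_0x(g)$ modulo $\varpi^{R-O(1)}$. Multiplication by the functions $\phi\circ x$ therefore makes $\mc{I}_J$ a $G$-equivariant module over $C^\infty(G/P,k)$. Such a module is induced from its stalk $\sigma$ at $x_0$, because the natural map $\mc{I}_J\ra\Ind_P^G\sigma$ is bijective on all stalks.

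We check that $u\in N$ acts trivially on $\sigma$. Let $f\in\mc{I}$. We must show that, for $R$ large, $f(ug)=f(g)$ whenever $g\in G_{J,R}$ and $x(g)\equiv x_0$ modulo $\varpi^R$. For $R$ large, both sides are left invariant under $1+\varpi^RM_n(\mf{o})$, so we may assume that $\gamma_1\in P(\mf{o})$. Then $u'=\gamma_1^{-1}u\gamma_1$ stays in a compact subset of $N$, and $a^{-1}u'a\equiv1$ modulo $\varpi^{R-O(1)}$. Hence $ug=\gamma_1a(a^{-1}u'a)\gamma_2$ lies in $gK_m$ for $R$ large.
\end{proof}

\begin{defi}
A representation of $G$ is \emph{elementary} if it is a finite direct sum of representations $\ind_H^GV$, where $H\supset\varpi^{\mb{Z}}$ is open and compact modulo $\varpi^{\mb{Z}}$, and some $H_m\subset H$ acts trivially on $V$. The space $V$ may have infinite dimension.
\end{defi}

\begin{theo}\label{depth}
If $X$ is elementary, then $E^j(X)=0$ for all $j<\delta$.
\end{theo}
\begin{proof}
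Let $j<\delta$. In the first two steps, $V$ is a vector space with trivial action.

\emph{Step 1: $E^j(R\Ind_{H_m}^GV)=0$.} Represent a class by a morphism out of $\pi'$, with $\pi'$ in degrees $\leq0$. By (iii), $H^a(\mb{S}\pi')$ has Gelfand-Kirillov dimension at most $a$. So the cohomology of $\tau_{<\delta}\mb{S}\pi'$ has dimension less than $\delta$, and by (iii) so does the cohomology of its dual. This dual therefore lies in $\mc{T}$, and
$$\pi''=\mb{S}(\tau_{\geq\delta}\mb{S}\pi')\ra\pi'$$
is a $\mc{T}$-isomorphism. For $a<\delta$ we have $\Ext^a_{K_m}(\pi'',k)=H^a(K_m,\tau_{\geq\delta}\mb{S}\pi')=0$. A finite free resolution of $k$ over $k[[K_m]]$ gives
$$\Ext^a_{K_m}(\pi'',V)=\Hom_k\big(\Tor_a^{k[[K_m]]}(k,\pi''),V\big),$$
so the same vanishing holds for any $V$. It then holds for $H_m=K_m\times\varpi^{\mb{Z}}$ too. By adjunction, every morphism $\pi''\ra R\Ind_{H_m}^GV[j]$ is zero.

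\emph{Step 2: $\varinjlim_mE^j(\ind_{H_m}^GV)=0$.} The Mackey formula gives (compare \cite{ss2})
$$R^b\Ind_{H_m}^GV=\varinjlim_l\prod_{g\in K_l\backslash G/H_m}H^b(g^{-1}K_lg\cap K_m,V).$$
For $l\geq2$, the group $g^{-1}K_lg\cap K_m$ is $1+\mc{L}$ for a lattice $\mc{L}\subset M_n(F)$ with $\mc{L}^2\subset p^2\mc{L}$. It is a uniform pro-$p$ group, with Frattini subgroup $1+p\mc{L}=g^{-1}K_{l+1}g\cap K_{m+1}$. By Lazard's theorem its cohomology is the exterior algebra on $H^1$. Restriction to $1+p\mc{L}$ is thus zero in positive degrees, for every $g$. Hence $R^b\Ind_{H_m}^GV\ra R^b\Ind_{H_{m+1}}^GV$ is zero for $b>0$. By (\ref{neg}) only finitely many $b$ contribute to $E^j$, so
$$\varinjlim_mE^j(\Ind_{H_m}^GV)=\varinjlim_mE^j(R\Ind_{H_m}^GV)=0.$$
Now apply Lemma \ref{asym}.

\emph{Step 3.} We argue by induction on $j$, the case $j<0$ being (\ref{neg}). Let $X=\ind_H^GV$ be elementary. For $m$ large, the embedding of $V$ in $\Ind_{H_m}^HV$ gives an embedding $X\hookrightarrow\ind_{H_m}^GV$ with elementary cokernel. These embeddings are compatible as $m$ varies. By induction, $E^j(X)$ injects into each $E^j(\ind_{H_m}^GV)$. It therefore injects into their direct limit, which is zero.
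\end{proof}

\subsection{Small dimension}
We need the following auxiliary bound. Timmins \cite{ti} proved that dimension one does not occur when $F\neq\mb{Q}_p$. The interpolation estimate below is of the kind used by Arsovski \cite{ar} for the $p$-adic Kakeya problem.

\begin{lemm}\label{lower}
We have $\delta\geq n-1$, and $\delta\geq n$ if $F\neq\mb{Q}_p$.
\end{lemm}
\begin{proof}
Put $f=[F:\mb{Q}_p]$. Let $N\simeq F^d$ be the unipotent radical of the parabolic subgroup of type $(d,1)$. Choose $v\neq0$ in $\pi$, fixed by $K_c$ with $c\geq1$. It is not fixed by $N$, because $N$ and $K_c$ generate a group containing $\SL_n(F)$ and $\pi$ is not a character.

Let $I_m$ be the annihilator of $v$ in the regular local ring $\Lambda_m=k[[p^{-m}\mf{o}^d]]$, which has dimension $fd$. This ideal is open and stable under $1+p^cM_d(\mf{o})$. If $t=\diag(p^m,\dots,p^m,1)$, then $t\Lambda_mv=\Lambda_0tv$ is fixed by $K_{m+c}$. Hence
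\begin{equation}\label{growth}
\dim_k\Lambda_m/I_m=O(p^{m\delta}).
\end{equation}

\emph{Step 1: a character of $\mf{o}^d$.} Choose $u\in N$ not fixing $v$, and put $X=[p^{-e}u]-1$, where $p^e\geq fd$. Then $X^{fd}\notin I_m$ for all large $m$. The Brian\c{c}on-Skoda theorem \cite{ls} says that the integral closure of $I_m^{fd}$ lies in $I_m$. So $X$ is not integral over $I_m$. There is thus a real valuation $w_m\geq0$ on $\Lambda_m$ with $w_m(I_m)\geq1$ and $w_m(X)\leq1$.

Let $w:\bigcup_m\Lambda_m\ra[0,\infty]$ be the limit of the $w_m$ along a non-principal ultrafilter. It is given by a homomorphism to a complete valued field $(L,w)$, and $w(I_m)\geq1$ for all $m$. Its restriction to $\Lambda_0$ is a continuous character $y=(y_1,\dots,y_d):\mf{o}^d\ra1+\mf{m}_L$. This character is non-trivial because $w(X)\leq1$; we may assume that $y_1\neq1$.

Let $\Theta$ be the group of characters $x\mapsto y_1(bx)$ of $\mf{o}$, for $b\in p^c\mf{o}$. The orbit of $y$ under $1+p^cM_d(\mf{o})$ contains $y_1\Theta\times\dots\times y_d\Theta$. Let $\ell(A)$ be the codimension in $\Lambda_0$ of the ideal of elements whose values on this product all have valuation $\geq A$. The map $h\mapsto h^{p^m}$ is a ring isomorphism $\Lambda_m\ra\Lambda_0$, and it sends $I_m$ into this ideal for $A=p^m$. So (\ref{growth}) gives
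\begin{equation}\label{ell}
\ell(A)=O(A^\delta).
\end{equation}

\emph{Step 2: interpolation.} Say that a finite subset $\mc{E}\subset k[[\mf{o}]]$ has \emph{cost} $A$ if the following holds. For every continuous character $z:\mf{o}\ra1+\mf{m}_L$ and every combination $h=\sum_{\epsilon\in\mc{E}}c_\epsilon\epsilon$ with $c_\epsilon\in L$, some value of $h$ on $z\Theta$ has valuation at most $\min w(c_\epsilon)+A$.

Suppose that $\mc{E}$ has cost $A$. Suppose also that $W\subset k[[\mf{o}]]$ is a $k$-subspace, each non-zero element of which takes a value of valuation $\leq A$ on $y_1\Theta$. Evaluating the elements of $W\otimes(k\mc{E})^{\otimes(d-1)}$ in one factor after another, we get
\begin{equation}\label{prod}
\ell(dA+1)\geq\dim W\cdot|\mc{E}|^{d-1}.
\end{equation}

Let $\Delta\subset1+\mf{m}_L$ be a compact subgroup isomorphic to $\mb{Z}_p^s$. By compactness, $w(\eta-1)=O(p^j)$ for $\eta\in\Delta\setminus\Delta^{p^{j+1}}$. Take representatives of $\Delta/\Delta^{p^l}$ as nodes for Lagrange interpolation. The denominators $\prod_{\eta'\neq\eta}(\eta-\eta')$ have valuation at most
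$$A_l=O\Big(\sum_{j<l}p^{(l-j)s}p^j\Big),$$
which is $O(lp^l)$ if $s=1$ and $O(p^{ls})$ if $s\geq2$. So on any coset of $\Delta$ in $1+\mf{m}_L$, a polynomial of degree $<p^{ls}$ takes a value whose valuation exceeds the least valuation of its coefficients by at most $A_l$.

The group $y_1(p^c\mf{o})$ is torsion-free, so it is isomorphic to $\mb{Z}_p^s$ with $1\leq s\leq f$. Let $T_1,\dots,T_f\in k[[\mf{o}]]$ be the group elements given by a $\mb{Z}_p$-basis of $\mf{o}$.

\emph{Step 3: the case $s=1$.} Here $y_1(x)=\eta^{\mu(x)}$ for a non-zero linear form $\mu:\mf{o}\ra\mb{Z}_p$. The pairing $\mu(bx)$ is non-degenerate. So, in the coordinates $T_i$, the group $\Theta$ contains the $f$-fold product of an open subgroup of $\eta^{\mb{Z}_p}$. The set $\mc{E}$ of monomials of degree $<p^l$ in each $T_i$ thus has cost $O(lp^l)$. Taking $W=k\mc{E}$ in (\ref{prod}) and comparing with (\ref{ell}), we get $\delta\geq fd$. This proves the lemma when $s=1$, in particular when $F=\mb{Q}_p$.

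\emph{Step 4: the case $s\geq2$.} The first $p^{ls}$ powers of the group element $[1]$ form a set $\mc{E}$ of cost $A=\kappa p^{ls}$, for a constant $\kappa$. By (\ref{ell}) and (\ref{prod}), we get $\delta>d$ if we can choose $W$ with $\dim W/A\ra\infty$ as $A\ra\infty$.

Let $J\subset k[[\mf{o}]]$ be the ideal of elements vanishing on $y_1\Theta$. It is radical and stable under $1+p^c\mf{o}$, so each of its minimal primes is stable under an open subgroup of $\mf{o}^\times$. Chai's rigidity theorem \cite{cha} says that a reduced irreducible closed formal subscheme of a formal torus over $k$, stable under an open subgroup of $\mb{Z}_p^\times$, is a subtorus. A subtorus stable under an open subgroup of $\mf{o}^\times$ is trivial or the whole torus. As $y_1\neq1$, we get $J=0$.

The supremum on $y_1\Theta$ is therefore a norm on $k[[\mf{o}]]$. Put $X_i=T_i-1$, numbered so that $w_0=w(y_1(X_1))$ is minimal. Then $X_1$ has constant valuation $w_0$ on $y_1\Theta$. For each $r$, we thus obtain a norm on the $k((X_1))$-vector space with basis $1,X_2,\dots,X_2^{r-1}$. It is equivalent to the norm given by the coefficients. So there is a constant $\kappa_r$ such that we may take for $W$ the span of the $X_1^iX_2^j$ with $j<r$ and $iw_0\leq A-\kappa_r$. Its dimension is at least $r(A-\kappa_r)/w_0$, and $r$ is arbitrary.
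\end{proof}

\section{The top degree}

We now apply Theorem \ref{depth} to the Drinfeld coverings.

\subsection{Affinoids in the Drinfeld tower}
The mod $p$ cohomology of an affinoid usually has infinite dimension, so the following lemma says more than smoothness.

\begin{lemm}\label{unif}
Let $Z\subset\Omega$ be an affinoid domain and let $Z'$ be its preimage in $Y_U$. For $m$ large, $K_m$ stabilises $Z'$ and acts trivially on all the groups $H^b(Z',k)$.
\end{lemm}
\begin{proof}
For $m$ large, the analytic group $\mb{K}_m=1+p^mM_n(\mc{O}_C)$ stabilises $Z\subset\mb{P}^d_C$. The pullbacks of $Z'$ to $\mb{K}_m\times Z$ by the action and by the projection are identified over $\{1\}\times Z$. They are finite \'etale and $Z$ is quasi-compact, so this identification extends over $\mb{K}_m\times Z$ after increasing $m$. We obtain a morphism $h:\mb{K}_m\times Z'\ra Z'$ lifting the action, with $h(1,-)$ the identity.

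For $g\in K_m$, the maps $g$ and $h(g,-)$ lift the same automorphism of $Z$, and both tend to the identity with $g$. So they agree after increasing $m$ again. Let $g\in K_{m+3}$ and let $\mb{D}$ be the closed unit disc. Restricting $h$ along $t\mapsto1+tp^{-3}(g-1)$ gives a morphism $\mb{D}\times Z'\ra Z'$, equal to the identity at $t=0$ and to $g$ at $t=p^3$. It remains to show that any class on $\mb{D}\times Z'$ has the same restriction to these two fibres.

Let $\mathrm{pr}:\mb{D}\times Z'\ra Z'$ be the projection. The stalks of $R\,\mathrm{pr}_*\mu_p$ are the cohomology groups of closed discs over algebraically closed fields \cite[\S 5.3]{ber}. These vanish above degree $1$ \cite[\S6.1]{ber}, and in degree $1$ they are the units modulo $p$-th powers. The zero section splits $R\,\mathrm{pr}_*\mu_p$ as $\mu_p\oplus R^1\mathrm{pr}_*\mu_p[-1]$, compatibly with restriction to the subdisc $\mb{D}'=\{|t|\leq|p|^3\}$. A unit on $\mb{D}$ is a constant times a series $1+\sum a_it^i$ with $|a_i|<1$, so it becomes a $p$-th power on $\mb{D}'$. Restriction to $\mb{D}'$ is therefore zero on the second summand. Hence every class on $\mb{D}\times Z'$ restricts on $\mb{D}'\times Z'$ to a pullback from $Z'$.
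\end{proof}

\subsection{Vanishing result}

\begin{theo}\label{top}
Let $\pi$ be a supersingular representation of $\GL_n(F)$ with $\Hom_G(\pi,\Hc^i)\neq0$. Then $i=n$, $F=\mb{Q}_p$ and $\delta(\pi)=n-1$.
\end{theo}
\begin{proof}
We have $i=n$ by Proposition \ref{range} and Theorem \ref{middle}. By Lemma \ref{lower}, it is enough to show that $\delta<n$. As $\pi$ is generated by one vector, it lies in $(\Hc^n)^U$ for some open subgroup $U\subset\mc{O}_D^\times$. Put $Y=Y_U$.

\emph{Step 1: a covering.} Let $\mc{B}$ be the building of $\mathrm{PGL}_n(F)$, viewed as the space of classes of norms on the $F$-rational linear forms. The usual map from the Berkovich space $\Omega$ to $\mc{B}$ is surjective. Fix an integer $R\geq1$. For a vertex $s$, let $Z_s\subset\Omega$ be defined by $|\lambda/\lambda'|\leq q^R$ for all primitive linear forms $\lambda,\lambda'$ in a lattice representing $s$. Finitely many of these inequalities suffice. As $R$ grows, these are the standard connected affinoids exhausting $\Omega$. Each $Z_s$ is the preimage of a compact convex subset $B_s\subset\mc{B}$.

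Let $\mc{N}$ be the nerve of the covering $(Z_s)$, which is also the nerve of $(B_s)$. It is locally finite and has finitely many $G$-orbits of simplices. Their stabilisers are open and compact modulo $\varpi^{\mb{Z}}$. By convexity, $H^*_c(\mc{N},k)=H^*_c(\mc{B},k)$, which is $\St$ placed in degree $d$ \cite{bs}.

For a simplex $\nu$, let $Y_\nu\subset Y$ and $X_\nu\subset\mc{M}_\infty$ be the preimages of $\bigcap_{s\in\nu}Z_s$. Every component of $Y$ surjects onto $\Omega$, so $H^0(Y,k)\ra H^0(Y_\nu,k)$ is injective. We choose $R$ so large that this map is bijective when $\nu$ is a vertex. This is possible because, as $R$ grows, the finite sets $\pi_0(Y_s)$ surject onto one another and have direct limit $\pi_0(Y)$.

\emph{Step 2: a complex.} By (a), each $X_\nu$ is a rational subset of an affinoid perfectoid. Let $A_\nu$ be the tilt of its ring of functions. As $\varphi-1$ is bijective on the open subgroup $A_\nu^{\circ\circ}$ of topologically nilpotent elements, the complex
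$$\mc{C}_\nu=\big[A_\nu/A_\nu^{\circ\circ}\xrightarrow{\varphi-1}A_\nu/A_\nu^{\circ\circ}\big]\otimes_{\mb{F}_p}k$$
computes $R\Gamma(X_\nu,k)$. The covering $(X_s)$ is locally finite and its members have quasi-compact closures. So cohomology with compact support is computed by alternating \v{C}ech cochains with finite support. Thus the total complex $\mc{C}$ of $\bigoplus_\nu\mc{C}_\nu$ is a complex of smooth representations of $G\times D^\times$, with $H^i(\mc{C})=\Hc^i$.

Let $\mc{C}_U\in\mc{D}(G)$ be the complex of continuous cochains of $U$ with values in $\mc{C}$. We compute $E^n(\mc{C}_U)$ in two ways.

\emph{Step 3: $E^n(\mc{C}_U)\neq0$.} By Theorem \ref{middle},
$$H^a(U,\Hc^d)=\St\otimes H^a(U,C^\infty(\Xi,k)).$$
The second factor has finite dimension, and $G$ acts on it through the determinant. So these representations lie in $\mc{T}$. By Proposition \ref{range} and Hochschild-Serre, $\tau_{<n}\mc{C}_U$ lies in $\mc{T}$, and so do the kernel and cokernel of $H^n(\mc{C}_U)\ra(\Hc^n)^U$. Using (\ref{neg}), we get
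$$E^n(\mc{C}_U)=E^0\big((\Hc^n)^U\big).$$
This is non-zero because $(\Hc^n)^U$ contains $\pi$.

\emph{Step 4: $E^j(\mc{C}_U)=0$ for $j\leq\delta$.} The finitely supported cochains of $\mc{N}$ with values in $H^0(Y,k)$ form a subcomplex $\mc{C}_0\subset\mc{C}_U$. It lies in $\mc{T}$ by Step 1. Filter $\mc{C}_U/\mc{C}_0$ by the dimension $a$ of the simplices. We have $R\Gamma(U,\mc{C}_\nu)=R\Gamma(Y_\nu,k)$. So the cohomology of the $a$-th graded piece in degree $a+b$ is
$$\bigoplus_{\dim\nu=a}H^b(Y_\nu,k)\ \text{ if } b>0,\qquad\bigoplus_{\dim\nu=a}H^0(Y_\nu,k)/H^0(Y,k)\ \text{ if } b=0,$$
with the usual orientation signs. By Lemma \ref{unif} these representations are elementary. By the choice of $R$, the one with $a=b=0$ is zero, so all of them sit in degrees $\geq1$. Theorem \ref{depth} and (\ref{neg}) now give $E^j(\mc{C}_U)=E^j(\mc{C}_U/\mc{C}_0)=0$ for $j\leq\delta$.

Steps 3 and 4 show that $\delta<n$.
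\end{proof}

\section{The mod $p$ Jacquet-Langlands correspondence}

In this section $n=2$, $F=\mb{Q}_p$ and $\varpi=p$. We put $\bar G=G/p^{\mb{Z}}$ and $K=\GL_2(\mb{Z}_p)$.

\subsection{Scholze's functor}
The Gross-Hopkins period map makes $\mc{M}_\infty$ a $\bar G$-torsor over $\mb{P}^1_C$. By descent, Scholze \cite{sch2} defines an exact functor $\tau\mapsto\mc{F}_\tau$ from smooth representations to $D^\times\times W_F$-equivariant \'etale sheaves on $\mb{P}^1_C$ with stalks $\tau$. He puts $\mc{S}^i(\tau)=H^i(\mb{P}^1_C,\mc{F}_\tau)$. We normalise the action of $G$ as he does.

The direct image with compact support of $k$ along the \'etale map $\mc{M}_{K_m}\ra\mb{P}^1_C$ is the sheaf attached to $\ind_{K_m}^{\bar G}k$. Passing to the limit, we get
$$\Hc^i=H^i(\mb{P}^1_C,\mc{F}_{\mc{H}}),\qquad\mc{H}=C_c^\infty(\bar G,k).$$
Here one of the two actions of $\bar G$ on $\mc{H}$ defines the sheaf, and the other gives the action on $\Hc^i$.

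Let $\pi$ be a supersingular representation of $\bar G$, with central character $\zeta$. By \cite{bl,br} there is an irreducible representation $\sigma$ of $K$ and an exact sequence
\begin{equation}\label{pres}
0\ra\ind_K^{\bar G}\sigma\xrightarrow{T}\ind_K^{\bar G}\sigma\ra\pi\ra0,
\end{equation}
where $T$ spans the Hecke operators supported on $K\diag(1,p)K$. The same construction with the dual $\sigma^\vee$ gives $\check\pi=\pi\otimes\zeta^{-1}\circ\det$.

\subsection{Comparison}

\begin{lemm}\label{ext}
We have $\Ext^a_{\bar G}(\pi,\Hc^1)=0$ for all $a$.
\end{lemm}
\begin{proof}
By (\ref{pres}), the functors $\Ext^a_{\bar G}(\pi,-)$ commute with filtered direct limits. By Theorem \ref{middle}, we may therefore replace $\Hc^1$ by a twist of $\St$. By Hochschild-Serre for the centre, it is enough to treat Ext groups with fixed central character $\zeta$. For $\GL_2(\mb{Q}_p)$, these can be computed among locally admissible representations, because injective objects there remain injective among smooth ones \cite[Proposition 5.16]{pa1}. They vanish because $\pi$ is alone in its block \cite{pa2}.
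\end{proof}

The next proof rests on the fact that $R\Hom_{\bar G}(\pi,\mc{H})=\check\pi[-1]$. This is a mod $p$ instance of Bernstein-Zelevinsky duality; see \cite{lsw} for the role of the locally analytic version on Drinfeld spaces.

\begin{theo}\label{gl2}
There is a $D^\times\times W_{\mb{Q}_p}$-equivariant isomorphism
$$\Hom_G(\pi,\Hc^2)\simeq\mc{S}^1(\check\pi).$$
Consequently $\pi\otimes\mc{S}^1(\check\pi)$ is a $G\times D^\times\times W_{\mb{Q}_p}$-subrepresentation of $\Hc^2$.
\end{theo}
\begin{proof}
We work in the category of \'etale sheaves of $k$-vector spaces on $\mb{P}^1_C$ with a smooth action of $\bar G$. Let $\mb{E}^i$ be the $i$-th Ext group from the constant sheaf $\pi$ to $\mc{F}_{\mc{H}}$. The functors $\Gamma(\mb{P}^1_C,-)$ and $\mc{H}om_{\bar G}(\pi,-)$ have exact left adjoints, so they preserve injectives. An injective object is the union of its invariants under the groups $K_m$. These invariants are injective sheaves, so the object is acyclic on the quasi-compact and quasi-separated space $\mb{P}^1_C$. We obtain two spectral sequences
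$$\Ext^a_{\bar G}(\pi,\Hc^b)\Rightarrow\mb{E}^{a+b},\qquad H^a\big(\mb{P}^1_C,\mc{E}xt^b_{\bar G}(\pi,\mc{F}_{\mc{H}})\big)\Rightarrow\mb{E}^{a+b}.$$
Both are equivariant for $D^\times\times W_{\mb{Q}_p}$. By Proposition \ref{range} and Lemma \ref{ext}, the first gives $\mb{E}^2=\Hom_G(\pi,\Hc^2)$.

The sheaf $\mc{E}xt^b_{\bar G}(\ind_K^{\bar G}\sigma,\mc{F}_{\mc{H}})$ is computed by continuous cochains of $K$, so its stalks are $\Ext^b_K(\sigma,\mc{H})$. It vanishes for $b>0$, because $\mc{H}$ is injective over $K$. For $b=0$ it is the sheaf attached to $\Hom_K(\sigma,\mc{H})=\ind_K^{\bar G}\sigma^\vee$. The operator $T$ acts on this representation by its transpose. The double coset $K\diag(1,p)K$ is stable under inversion in $\bar G$, so the transpose is a non-zero multiple of the operator $T$ for $\sigma^\vee$. It is injective with cokernel $\check\pi$. By (\ref{pres}), $\mc{E}xt^b_{\bar G}(\pi,\mc{F}_{\mc{H}})$ is $\mc{F}_{\check\pi}$ for $b=1$ and zero otherwise. The second spectral sequence thus gives $\mb{E}^2=\mc{S}^1(\check\pi)$.

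The last assertion follows from Schur's lemma.
\end{proof}

For $p\geq5$, Pa\v{s}k\={u}nas has shown that $\mc{S}^1$ is non-zero on every supersingular representation \cite[Theorem 6.3 and Remark 6.4]{pa3}. Suppose moreover that $\sigma$ is a twist of $\Sym^rk^2$ with $2\leq r\leq p-3$, and let $\bar\rho$ be the irreducible Galois representation attached to $\check\pi$ in the normalisation of \cite{hw}. Hu and Wang \cite[Theorem 1.3]{hw} prove that $\mc{S}^1(\check\pi)\simeq\bar\rho(-1)\otimes\mathrm{JL}(\bar\rho)$ for an admissible representation $\mathrm{JL}(\bar\rho)$ of $D^\times$. We deduce

\begin{coro}
If $p\geq5$, every supersingular representation of $\bar G$ embeds in $\Hc^2$. If moreover $2\leq r\leq p-3$, the sum of all subrepresentations of $\Hc^2$ isomorphic to $\pi$ is
$$\pi\otimes\bar\rho(-1)\otimes\mathrm{JL}(\bar\rho).$$
\end{coro}

\section{Concluding remarks}

\subsection{Finite levels}
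Theorem \ref{middle} and Corollary \ref{inv} determine the middle cohomology at every level of both towers:
$$H^{n-1}_c(\mc{M}_K,k)=(\St\otimes\,C^\infty(\Xi,k))^K,\qquad H^{n-1}_c(Y_U,k)=\St\otimes H^0(Y_U,k).$$
In particular each connected Drinfeld covering has the same mod $p$ group $H^{n-1}_c$ as $\Omega$ itself.

\subsection{The remaining case}
Does $\GL_n(\mb{Q}_p)$ with $n\geq3$ have a supersingular representation of Gelfand-Kirillov dimension $n-1$? This is the dimension of the representations induced from a character of the parabolic subgroup of type $(n-1,1)$. A negative answer would remove the last case left open by Theorem \ref{top}. Note also that in degree $n$ our results concern subrepresentations only; we make no claim about the subquotients of $\Hc^n$.

\begin{thebibliography}{CDHN}

\bibitem[Ar]{ar} B. Arsovski, \emph{The $p$-adic Kakeya conjecture}, J. Amer. Math. Soc. 37 (2024).

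\bibitem[BL]{bl} L. Barthel, R. Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. 75 (1994).

\bibitem[Ber]{ber} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[BBK]{bbk} J. Bernstein, R. Bezrukavnikov, D. Kazhdan, \emph{Deligne-Lusztig duality and wonderful compactification}, Selecta Math. 24 (2018).

\bibitem[BS]{bs} A. Borel, J.-P. Serre, \emph{Cohomologie d'immeubles et de groupes $S$-arithm\'etiques}, Topology 15 (1976).

\bibitem[Br]{br} C. Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\mb{Q}_p)$ I}, Compositio Math. 138 (2003).

\bibitem[Cha]{cha} C.-L. Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. 12 (2008).

\bibitem[Cho]{cho} P. Chojecki, \emph{On mod $p$ non-abelian Lubin-Tate theory for $\GL_2(\mb{Q}_p)$}, Compositio Math. 151 (2015). Numbering as in the preprint of March 2013.

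\bibitem[CDHN]{cdhn} P. Colmez, G. Dospinescu, J. Hauseux, W. Nizio\l, \emph{$p$-adic \'etale cohomology of period domains}, Math. Ann. 381 (2021).

\bibitem[CDN1]{cdn1} P. Colmez, G. Dospinescu, W. Nizio\l, \emph{Cohomologie $p$-adique de la tour de Drinfeld: le cas de la dimension 1}, J. Amer. Math. Soc. 33 (2020).

\bibitem[CDN2]{cdn2} P. Colmez, G. Dospinescu, W. Nizio\l, \emph{Factorisation de la cohomologie \'etale $p$-adique de la tour de Drinfeld}, Forum Math. Pi 11 (2023).

\bibitem[Dr]{dr} V. Drinfeld, \emph{Elliptic modules}, Math. USSR Sbornik 23 (1974).

\bibitem[EP]{ep} M. Emerton, V. Pa\v{s}k\={u}nas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem[Fa]{fa} L. Fargues, \emph{L'isomorphisme entre les tours de Lubin-Tate et de Drinfeld et applications cohomologiques}, in Progress in Math. 262, Birkh\"auser, 2008.

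\bibitem[HR]{hr} T. Haines, M. Rapoport, \emph{Shimura varieties with $\Gamma_1(p)$-level via Hecke algebra isomorphisms: the Drinfeld case}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[HM]{hm} D. Hansen, L. Mann, \emph{$p$-adic sheaves on classifying stacks, and the $p$-adic Jacquet-Langlands correspondence}, arXiv:2207.04073.

\bibitem[Her]{her} F. Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. 186 (2011).

\bibitem[Hey]{hey} C. Heyer, \emph{The left adjoint of derived parabolic induction}, Math. Z. 305 (2023).

\bibitem[HW]{hw} Y. Hu, H. Wang, \emph{On some mod $p$ representations of quaternion algebra over $\mb{Q}_p$}, Compositio Math. 160 (2024); arXiv:2201.01464.

\bibitem[Ko]{ko} J. Kohlhaase, \emph{Smooth duality in natural characteristic}, Adv. Math. 317 (2017).

\bibitem[LSW]{lsw} Z. Li, B. Su, Z. Wu, \emph{Bernstein-Zelevinsky duality for equivariant vector bundles on Drinfeld spaces}, arXiv:2611.23831.

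\bibitem[LS]{ls} J. Lipman, A. Sathaye, \emph{Jacobian ideals and a theorem of Brian\c{c}on-Skoda}, Michigan Math. J. 28 (1981).

\bibitem[Pa1]{pa1} V. Pa\v{s}k\={u}nas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES 118 (2013).

\bibitem[Pa2]{pa2} V. Pa\v{s}k\={u}nas, \emph{Blocks for mod $p$ representations of $\GL_2(\mb{Q}_p)$}, in Automorphic forms and Galois representations, vol. 2, Cambridge Univ. Press, 2014.

\bibitem[Pa3]{pa3} V. Pa\v{s}k\={u}nas, \emph{On some consequences of a theorem of J. Ludwig}, J. Inst. Math. Jussieu 21 (2022); arXiv:1804.07567.

\bibitem[Pu]{pu} M. van der Put, \emph{Serre duality for rigid analytic spaces}, Indag. Math. 3 (1992).

\bibitem[Ri]{ri} C. Riehm, \emph{The norm 1 group of a $\mf{p}$-adic division algebra}, Amer. J. Math. 92 (1970).

\bibitem[SS1]{ss1} P. Schneider, C. Sorensen, \emph{Duals in natural characteristic}, arXiv:2202.01800.

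\bibitem[SS2]{ss2} P. Schneider, C. Sorensen, \emph{Derived smooth induction with applications}, arXiv:2402.01504.

\bibitem[Sch1]{sch1} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem[Sch2]{sch2} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin-Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[SW]{sw} P. Scholze, J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).

\bibitem[Str]{str} M. Strauch, \emph{Geometrically connected components of Lubin-Tate deformation spaces with level structures}, Pure Appl. Math. Q. 4 (2008).

\bibitem[Ti]{ti} J. Timmins, \emph{The canonical dimension of modules for Iwasawa algebras}, Selecta Math. (2026).

\bibitem[We]{we} J. Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. 205 (2016).

\end{thebibliography}
\end{document}
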